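\documentclass[a4paper,10pt]{article}
\usepackage{amsfonts,amsmath,amssymb,cite}

\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newenvironment{proof}{\smallskip\noindent{\bf Proof: }}{\hfill$\Box$\medskip}

\title{The theorems of Hedlund and Furstenberg\\ for smooth foliations of 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\cF$ be a minimal $C^2$ foliation of a closed 3-manifold by hyperbolic surfaces. We prove that its horocycle flow is minimal unless $\cF$ is, up to a finite cover and a homeomorphism, the central stable foliation of an algebraic Anosov flow. This is false in class $C^{1+\alpha}$ for every $\alpha<1$. If $\cF$ is $C^\infty$ and the leafwise metric is H\"older, we prove that the horocycle flow is uniquely ergodic, except possibly when $\cF$ comes from the suspension of a toral automorphism. In every codimension, we also classify the horocycle-invariant measures on minimal sets of transversely conformal foliations that have no holonomy invariant measure.
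\end{abstract}

\section{Introduction}

The horocycle flow of a closed hyperbolic surface is minimal, by a theorem of Hedlund \cite{Hedlund}, and uniquely ergodic, by a theorem of Furstenberg \cite{Furstenberg}. Ratner's work \cite{Ratner} turned these facts into a general principle: on a homogeneous space of finite volume, a unipotent orbit is dense and equidistributed unless there is an algebraic reason for it not to be.

A foliation by hyperbolic surfaces also has geodesic and horocycle flows. They generate an action of the affine group $B$ on the unit tangent bundle of the foliation, which in general is far from homogeneous. Mart\'{\i}nez, Matsumoto and Verjovsky \cite{MMV} raised the problem of extending Hedlund's theorem to minimal foliations and laminations. They found that the central stable foliation of a transitive Anosov flow in dimension three is always an exception, because even the $B$-action fails to be minimal. They asked whether minimality of the $B$-action implies minimality of the horocycle flow.

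The horocycle flow is now known to be minimal for homogeneous Lie foliations \cite{AD}, and when some leaf has an essential loop without holonomy \cite{ADMV1}. Unique ergodicity has been proved for Riemannian foliations \cite{ADMV2} and for many flat projective bundles \cite{BG,BEW}. In codimension one, Matsumoto \cite{Mat1} answered the question of \cite{MMV} affirmatively. His theorem does not say which foliations have a minimal $B$-action, and so does not say which foliations satisfy Hedlund's theorem.

In this paper we determine them, and we find that in the smooth case the only obstructions are algebraic. {\em The horocycle flow of a minimal $C^2$ foliation of a closed 3-manifold by hyperbolic surfaces is minimal unless, up to finite covers and topological conjugacy, the foliation is the central stable foliation of the geodesic flow of a closed hyperbolic surface or of the suspension of a hyperbolic toral automorphism} (Theorem \ref{thm:hedlund}). For instance, there is no exception on any hyperbolic 3-manifold. The regularity $C^2$ cannot be lowered to $C^{1+\alpha}$ with $\alpha<1$.

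We then turn to Furstenberg's theorem. {\em If the foliation is $C^\infty$ and the leafwise metric is H\"older, the horocycle flow is uniquely ergodic, except possibly in the suspension case} (Theorem \ref{thm:furstenberg}). It follows that large leafwise discs equidistribute, a property studied in \cite{BG,Mat2}. The main step holds in every codimension for transversely conformal foliations without holonomy invariant measure, and answers the question of \cite{MMV} for them (Theorem \ref{thm:conformal}).

The proof of Theorem \ref{thm:hedlund} starts from a proper closed $B$-invariant set. A counting argument shows that holonomy contracts, with bounded distortion, in all directions outside this set. The second derivative of the holonomy then defines a function of bounded variation at infinity in each leaf, and minimality forces it to be constant or strictly monotone. These two cases lead to the two algebraic models.

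Several ideas come from earlier work. Ghys \cite{Ghys} constructed a transverse projective structure for $C^2$ Anosov foliations, and Barbot \cite{Barbot} proved that Anosov flows with such a structure are topologically algebraic. Section 4.1 follows their line of thought; our main task is to obtain a flow, and its hyperbolicity, from the failure of minimality alone. Sums of derivatives over connected spheres were used for one-ended groups of circle diffeomorphisms by Filimonov and Kleptsyn \cite{FK}. Section 5 rests on the contraction theorem of Deroin and Kleptsyn \cite{DK}, and compares long horocycles in the manner of \cite{Marcus,Coudene,Dolgopyat}. The use of short closed geodesics at its end is close to \cite{Sarig,ADMV1}.

\section{Foliations by hyperbolic surfaces}

\subsection{The geodesic and horocycle flows}

Put $G=PSL(2,\R)$. As in \cite{MMV}, a compact lamination by hyperbolic surfaces $(M,\cF)$ has charts $D_\alpha\times T_\alpha$, with $D_\alpha\subset\H$, whose transition maps act on the first factor by elements $g_{\alpha\beta}(t)\in G$ depending continuously on $t$. The group $G$ acts on the right, locally freely, on the leafwise unit tangent bundle $\hat M$. Write
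$$
a_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad
u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad
v_s=\begin{pmatrix}1&0\\s&1\end{pmatrix},
$$
so that $a_tu_sa_{-t}=u_{e^ts}$ and $a_tv_sa_{-t}=v_{e^{-t}s}$. The geodesic flow is $x\mapsto xa_t$, the horocycle flow is $x\mapsto xu_s$, and together they generate the action of $B$. There are no periodic horocycles, since the geodesic flow would make them arbitrarily short.

When $\cF$ is minimal we shall use the following facts.
\begin{itemize}
\item[(F1)] The $B$-action has a unique minimal set, which we denote by $\cM$ \cite[Theorem 3]{MMV}.
\item[(F2)] If the leaves are the orbits of a continuous locally free action of $B$ on $M$, then $\cM$ meets each fibre of $\hat M\to M$ in one point \cite[Proposition 1]{MMV}.
\item[(F3)] If $\cM=\hat M$, there is no continuous map $\Theta:\hat M\to\R/T\Z$, $T>0$, with $\Theta(xa_t)=\Theta(x)+t$ \cite[Proposition 5]{MMV}.
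\end{itemize}

\subsection{Algebraic foliations}

Let $H$ be either the group Sol or the universal cover $\tilde G$ of $G$, and let $\Gamma$ be a cocompact lattice in $H$. The right orbits of a subgroup of $H$ isomorphic to $B$ foliate $\Gamma\backslash H$. We call a foliation of a closed 3-manifold {\em algebraic} if its lift to some finite cover is topologically conjugate to one of these. It is of {\em Sol type} or of {\em Fuchsian type} according to $H$. Up to finite covers these are Examples 2 and 5 of \cite{MMV}: the central stable foliations of suspensions of hyperbolic toral automorphisms, and of geodesic flows of closed hyperbolic surfaces.

\subsection{Holonomy and nearby leaves}

From here to the end of Section 4, $M$ is a closed connected 3-manifold and $\cF$ is a minimal $C^2$ foliation by hyperbolic surfaces. The hyperbolic structure is only assumed to be transversely continuous. Except in Theorem \ref{thm:hedlund}, we suppose that $\cF$ is transversely oriented. The letters $c$ and $C$ denote positive constants which may change from line to line.

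Let $n_\tau$ be the flow of a smooth vector field positively transverse to $\cF$. Distances, balls and rays will always be taken in the universal cover $\tilde L\simeq\H$ of a leaf $L$, and a point of $\tilde L$ has the same name as its image in $M$. For $o,z\in\tilde L$, the holonomy from the transversal $\tau\mapsto n_\tau(o)$ to the transversal $\tau\mapsto n_\tau(z)$ is a germ $h_{o,z}$ of an increasing $C^2$ diffeomorphism of $(\R,0)$. Put
$$
y_o(z)=h_{o,z}'(0),\qquad p_o(z)=h_{o,z}''(0)/h_{o,z}'(0).
$$
The chain rule gives
\begin{equation}\label{eq:chain}
y_o(w)=y_o(z)\,y_z(w),\qquad p_o(w)=p_o(z)+y_o(z)\,p_z(w).
\end{equation}
When $o$ is fixed we write $h_z$, $y(z)$ and $p(z)$. For $x\in\hat M$ and $t\in\R$, we write $y(x,t)$ for the derivative of the holonomy along the geodesic from $x$ to $xa_t$. For each $R$, the maps $h_{z,w}$ with $d(z,w)\le R$ are defined on a common interval and form a compact family in the $C^2$ topology.

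Fix a small $\delta>0$. We say that a convex set $\Omega\subset\tilde L$, with base point $o\in\Omega$, {\em carries} an interval $I\ni0$ if, for every $z\in\Omega$, the holonomy $h_z$ along $[o,z]$ is defined on $I$ and $h_z(I)\subset[-\delta,\delta]$. In that case let $\tau\in I$, let $L_\tau$ be the leaf through $n_\tau(o)$, and choose $o^\tau\in\tilde L_\tau$ over $n_\tau(o)$. The map $z\mapsto n_{h_z(\tau)}(z)$ lifts to a map $z\mapsto z^\tau$ from $\Omega$ to $\tilde L_\tau$, which we call a {\em copy} of $\Omega$. If $\delta$ is small enough, the following hold.
\begin{itemize}
\item[(C1)] We have $\frac12d(z,w)-C\le d(z^\tau,w^\tau)\le2d(z,w)+C$. Indeed, by continuity of the hyperbolic structure, copies are almost isometric on balls of a large fixed radius, and local quasi-geodesics in $\H$ are global ones. By the Morse lemma, the copy of a segment or ray is at uniformly bounded distance from a geodesic segment or ray. If the ray ends at $\eta\in\partial\tilde L$, we denote the end of its copy by $\eta^\tau$.
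\item[(C2)] Consequently, the unit vector at $o^\tau$ pointing to $z^\tau$ is determined, up to an error $O(e^{-t/2})$, by the copy of the initial piece of $[o,z]$ of length $t$. In particular the vector pointing to $\eta^\tau$ is continuous in $\tau$.
\item[(C3)] Each arc $n_{[-\delta,\delta]}(m)$ is embedded in a foliation chart, and its preimage in the universal cover of any leaf is uniformly discrete. A copy of $\Omega$ is determined by the image of any one given point.
\end{itemize}

\section{Proper minimal sets for the action of the affine group}

Throughout this section we assume that $\cM\ne\hat M$. For a leaf $L$, let $K_L\subset\partial\tilde L$ be the set of forward endpoints of the vectors of $T^1\tilde L$ lying over $\cM$. It is closed and nonempty. A vector lies over $\cM$ exactly when its forward endpoint belongs to $K_L$. Our aim is to prove that every $K_L$ is a single point.

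The first lemma is a topological version of \cite[Proposition 3]{MMV}.

\begin{lemma}\label{lem:generic}
Each $K_L$ is nowhere dense. There is a leaf $L_*$ for which $K_{L_*}$ is a single point $\xi_*$, and the vectors of $\cM$ tangent to $L_*$ are dense in $\cM$.
\end{lemma}

\begin{proof}
If $K_L$ contained an arc, then by moving towards an interior point of the arc and taking a limit we would find a whole fibre of $\hat M$ in $\cM$. Then $\cM$ would contain the unit tangent bundle of a leaf, and so would be $\hat M$.

The angular diameter $\Delta(m)$ of $\cM\cap T^1_m\cF$ is upper semicontinuous. Moving towards a point outside $K_L$, we see that the open set $\{\Delta<\eps\}$ contains arbitrarily large leafwise balls. It is therefore dense, and by Baire's theorem $\Delta$ vanishes somewhere. This gives $L_*$. The last assertion follows from the minimality of $\cM$.
\end{proof}

\subsection{Contraction of the holonomy}

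Balls in a leaf grow exponentially, whereas a neighbourhood of a ray grows linearly. This forces holonomy to contract as we move away from $K_L$.

\begin{lemma}\label{lem:shrink}
For each $R$ there is a function $\eps_R(t)$, tending to $0$ as $t\to\infty$, with the following property. Let a segment $[o,z]$ of length $t$ carry $I$, and let $J\subset I$ be an interval. Suppose that for every copy in $\tilde L_*$ with $\tau\in J$, the ray $[z^\tau,\xi_*)$ passes within distance $R$ of $o^\tau$. Then $|h_z(J)|\le\eps_R(t)$.
\end{lemma}

\begin{proof}
Suppose that $|h_z(J)|\ge\eps$. We must bound $t$ in terms of $\eps$ and $R$, so assume that $t$ is large. Fix $b\in\tilde L_*$, and let $E$ be the set of points of the ball $B(b,t/4)$ lying over the arc $n_{h_z(J)}(z)$. By minimality and compactness, this arc meets every leafwise ball of a certain radius depending only on $\eps$. Hence $\#E\ge c(\eps)e^{t/4}$.

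Each point of $E$ is the end $z^\tau$ of a copy of $[o,z]$, and by (C3) different points give different initial points $o^\tau$. There is a point of $[z^\tau,\xi_*)$ within $R$ of $o^\tau$. By (C1), its distance from $z^\tau$ exceeds $t/4+1$. Since the triangle $(b,z^\tau,\xi_*)$ is $1$-thin, this point is within $1$ of $[b,\xi_*)$. Thus all the points $o^\tau$ lie in $B(b,3t)$ and within $R+1$ of one fixed ray. They form a uniformly discrete set, so $\#E\le C(R)t$. The two estimates bound $t$.
\end{proof}

A {\em sector} is the union $\Omega$ of the rays from a point $o\in\tilde L$ to a closed arc $A\subset\partial\tilde L\setminus K_L$ of angle less than $\pi$. In the next proposition the constants depend on the sector.

\begin{proposition}\label{prop:sector}
Every sector $\Omega$ carries an interval $I=[-a,a]$, $a>0$, such that:
\begin{itemize}
\item[(i)] there is $R$ such that, for all $\tau\in I$, $z\in\Omega$ and $\xi\in K_{L_\tau}$, the ray $[z^\tau,\xi)$ passes within $R$ of $o^\tau$;
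\item[(ii)] $C^{-1}y(z)\le h_z'(\tau)\le Cy(z)$ for all $\tau\in I$ and $z\in\Omega$;
\item[(iii)] $y(z)\to0$ as $z\to\infty$ in $\Omega$;
\item[(iv)] $\int_{\Omega\cap B(o,T)}y\le CT$ for all $T\ge1$, the integral being taken with respect to hyperbolic area.
\end{itemize}
\end{proposition}

\begin{proof}
{\em The interval.} The vectors at $o$ pointing to $A$ form a compact set disjoint from $\cM$. By (C2), if $a$ is small and $[o,z]\subset\Omega$ is a sufficiently long segment carrying $I$, then the vector at $o^\tau$ pointing to $z^\tau$ lies in a fixed compact set disjoint from $\cM$. Its angle with the directions of $K_{L_\tau}$ is bounded below. This proves (i) along any segment that carries $I$, with $R$ independent of $a$; for segments of bounded length the assertion is trivial.

Choose $t_1$ with $\eps_R(t)<\delta$ for $t\ge t_1$. Decrease $a$ so that $|h_z(I)|<\delta$ when $d(o,z)\le t_1$. By Lemma \ref{lem:shrink}, no ray of $\Omega$ has a first point where $|h_z(I)|=\delta$. So $\Omega$ carries $I$, (i) holds, and the function $\ell(z)=|h_z(I)|$ tends to $0$ at infinity.

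{\em The integral of $\ell$.} For $z\in\Omega$, let $\Omega_z$ be the set of $w\in\Omega$ such that $[o,w]$ passes within $1$ of $z$. In particular $\Omega_o=\Omega$. We claim that
\begin{equation}\label{eq:packing}
\int_{\Omega_z\cap B(z,T)}\ell\le CT\qquad(z\in\Omega,\ T\ge1).
\end{equation}
Take a maximal $1$-separated subset $N$ of the domain of integration. The integral is at most $C\sum_{w\in N}\ell(w)$, and this sum is the total length of the arcs $n_{h_w(I)}(w)$. Working in a finite atlas, it suffices to show that each plaque meets at most $CT$ of these arcs.

Lift the plaque to the universal cover $\tilde L'$ of its leaf. Choose a point $b$ in the lift and a point $\xi\in K_{L'}$. Each arc that meets the plaque gives a copy of $\Omega$ in $\tilde L'$, with $w^\tau$ at bounded distance from $b$. By (i) and (C1), the point $z^\tau$ is at bounded distance from $[b,\xi)$ and within $2T+C$ of $b$. By (C3) there are at most $CT$ such copies. By (C1) each of them accounts for a bounded number of points $w\in N$. This proves (\ref{eq:packing}).

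{\em Distortion.} Let $\kappa(z)$ be the oscillation of $\log h_z'$ on $I$. If $d(z,w)\le1$, then $|\kappa(z)-\kappa(w)|\le C\ell(z)$. To bound $\kappa$, it is therefore enough to join each $z$ to $o$ by a path in $\Omega$ whose {\em $\ell$-length}, the integral of $\ell$ along the path, is bounded.

We may assume that $t=d(o,z)\ge1$. The rays from $o$ in $\Omega$ which pass within $1$ of $z$ fill an angle at least $ce^{-t}$. Integrate, with respect to the angle, the $\ell$-lengths of their parts beyond radius $t$. By (\ref{eq:packing}) the result is at most
$$
\int_{\Omega_z\setminus B(o,t)}\frac{\ell(w)}{\sinh d(o,w)}\le Ce^{-t}\sum_{k\ge0}(k+3)e^{-k}.
$$
So one of these rays has bounded $\ell$-length beyond radius $t$. In particular we can fix a ray $r_0$ from $o$ of finite $\ell$-length. Moreover, (\ref{eq:packing}) with $z=o$ gives arbitrarily large radii $T$ for which the arc $\Omega\cap\partial B(o,T)$ has bounded $\ell$-length. Now go from $z$ to the ray found above, follow it out to such an arc, follow the arc to $r_0$, and return along $r_0$ to $o$. This path has bounded $\ell$-length.

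This proves (ii). Hence $y$ is comparable to $\ell$, and (iii) and (iv) follow.
\end{proof}

\subsection{The second derivative at infinity}

For a sector $\Omega$ and a subarc $A'\subset A$, let $S_{A'}(t)$ be the integral of $y$, with respect to length, along the arc of $\partial B(o,t)$ that subtends $A'$. By Proposition \ref{prop:sector}(iv),
\begin{equation}\label{eq:circles}
\liminf_{t\to\infty}S_A(t)<\infty.
\end{equation}
Call a point $\eta\in\partial\tilde L\setminus K_L$ {\em summable} if $y$ is integrable along the ray $[o,\eta)$. This does not depend on $o$. Again by (iv), almost every point outside $K_L$ is summable.

\begin{lemma}\label{lem:charts}
Let $\eta$ be a summable point in the interior of $A$. As $z\to\eta$ at bounded distance from $[o,\eta)$, the maps $h_z/y(z)$ converge in $C^2(I)$ to a diffeomorphism $H_{o,\eta}$ onto an interval. We have $H_{o,\eta}(0)=0$, $H'_{o,\eta}(0)=1$ and, as germs,
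\begin{equation}\label{eq:base}
H_{z,\eta}\circ h_{o,z}=y_o(z)\,H_{o,\eta}\qquad(z\in\tilde L).
\end{equation}
For $\tau$ in the interior of $I$, the point $\eta^\tau$ is summable, and the germ $H_{o^\tau,\eta^\tau}$ is the composition of $H_{o,\eta}(\tau+\cdot\,)$ with an affine map.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:sector}(ii), the function $h_z''/h_z'$ changes by at most $Cy(z)$, uniformly on $I$, when $z$ moves a distance at most $1$. This gives the convergence. Rays from different points to $\eta$ stay at bounded distance, which gives (\ref{eq:base}).

By Proposition \ref{prop:sector}(i), $\eta^\tau\notin K_{L_\tau}$. The copy of $[o,\eta)$ stays at bounded distance from $[o^\tau,\eta^\tau)$, and the holonomy along it is $h_z(\tau+\cdot\,)-h_z(\tau)$. Since $h'_z(\tau)\le Cy(z)$, the last assertion follows.
\end{proof}

Put $p_o(\eta)=H''_{o,\eta}(0)=\lim p_o(z)$. The second formula of (\ref{eq:chain}) remains true for $w=\eta$. By the lemma,
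\begin{equation}\label{eq:cont}
p_{o^\tau}(\eta^\tau)=H''_{o,\eta}(\tau)/H'_{o,\eta}(\tau)\quad\mbox{is continuous in }\tau.
\end{equation}
We regard $p=p_o$ as a function on the set of summable points, and we orient $\partial\tilde L$ by the orientation of the leaves.

\begin{proposition}\label{prop:monotone}
Either $p$ is constant on every component of every $\partial\tilde L\setminus K_L$, or it is strictly increasing on all of them, or it is strictly decreasing on all of them.
\end{proposition}

\begin{proof}
Consider positively oriented arcs $[\eta,\eta']$ which are disjoint from $K_L$ and have summable endpoints. Call such an arc a {\em rise} if $p(\eta')>p(\eta)$ and a {\em fall} if $p(\eta')<p(\eta)$. By (\ref{eq:chain}) this is independent of the base point. Its {\em size} is $|p(\eta')-p(\eta)|$, which does depend on the base point.

Suppose that some leaf has a rise. By (C2) and (\ref{eq:cont}), the rise persists in the leaves through a short transverse arc. Every point of every leaf is at bounded leafwise distance from this arc. Hence there is $c>0$ such that, seen from any point $z$ of any $\tilde L$, there is a rise of size at least $c$ at angular distance at least $c$ from $K_L$.

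Now let $\Omega$ be any sector, and let $z\in\Omega$ be at a large distance $t$ from $o$. Seen from $z$, the set $K_L$ is within angle $O(e^{-t})$ of the direction of $o$. Returning to the base point $o$ and using (\ref{eq:chain}), we obtain:
\begin{itemize}
\item[$(*)$] there is a rise of size at least $c\,y(z)$ within angle $Ce^{-t}$ of the direction of $z$.
\end{itemize}
In particular every arc disjoint from $K_L$ contains a rise. The same reasoning applies to falls. It remains to show that rises and falls cannot both exist.

Suppose that they do, and fix a sector. By (\ref{eq:chain}), $|p(z)-p(w)|\le Cy(z)$ when $d(z,w)\le1$. Summing along circular arcs gives, for summable $\eta<\eta'$ in $A$,
\begin{equation}\label{eq:var}
|p(\eta')-p(\eta)|\le C\liminf_{t\to\infty}S_{[\eta,\eta']}(t).
\end{equation}
By (\ref{eq:circles}), the total variation $V$ of $p$ on $A$ is finite. Let $A'$ be a rise in the interior of $A$. By (\ref{eq:var}), $S_{A'}(t)$ is bounded away from $0$ for large $t$.

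Take summable points $\eta_0<\dots<\eta_k$ in $A$, with $A'\subset(\eta_0,\eta_k)$. For large $t$, place points $z_j$ along the arc of radius $t$ subtending $A'$, at a fixed large spacing. The small arcs that $(*)$ assigns to these points are then disjoint. Discard the at most $k+1$ of them that contain some $\eta_i$. Since $y\to0$, the remaining points satisfy $\sum_jy(z_j)\ge c_1>0$ for large $t$, with $c_1$ independent of the $\eta_i$.

The arc assigned to $z_j$ contains both a rise and a fall of size at least $c\,y(z_j)$. The variation of a function on an interval is the absolute value of its increment plus twice the smaller of its positive and negative variations. Applying this to each $[\eta_{i-1},\eta_i]$, we get
$$
V\ge\sum_{i=1}^k|p(\eta_i)-p(\eta_{i-1})|+2cc_1.
$$
The supremum over the $\eta_i$ gives $V\ge V+2cc_1$, which is absurd.
\end{proof}

We refer to the first alternative as the {\em constant case}, and to the other two as the {\em monotone case}.

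\subsection{The minimal set is a section}

\begin{proposition}\label{prop:section}
Every $K_L$ is a single point. Moreover, there are $c,\lambda>0$ such that $y(x,t)\ge ce^{\lambda t}$ for all $x\in\cM$ and $t\ge0$.
\end{proposition}

We shall use a standard consequence of compactness. If a continuous multiplicative cocycle over a flow on a compact space exceeds $1$ at some positive time for each starting point, then it grows exponentially, uniformly. The same applies to its reciprocal and to the reversed flow.

\begin{proof}
{\em The monotone case.} Suppose that $K_L$ contains two points $\xi_1\ne\xi_2$. Choose summable points $\eta,\eta'$ which separate them. By strict monotonicity we can arrange that $p(\eta)\ne p(\eta')$. By (\ref{eq:cont}), the sign of $p_{o^\tau}(\eta^\tau)-p_{o^\tau}(\eta'^\tau)$ is constant for small $\tau$.

When $L_\tau=L_*$, this sign is determined by the cyclic order of $(\xi_*,\eta^\tau,\eta'^\tau)$, and it changes when the order is reversed. By Lemma \ref{lem:generic}, there are arbitrarily small such $\tau$ for which the direction of $\xi_*$ is close to that of $\xi_1$, and others for which it is close to that of $\xi_2$. These give opposite cyclic orders, a contradiction.

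Thus each $K_L$ is a point. The backward ray of any $x\in\cM$ ends outside $K_L$, so $y(x,-t)\to0$ by Proposition \ref{prop:sector}. The exponential estimate follows.

\smallskip
{\em The constant case.} The function $p$ is constant on $\partial\tilde L_*\setminus\{\xi_*\}$. By (\ref{eq:cont}) and the density of $L_*$, in every leaf the number $p_m(\eta)$ is independent of the summable point $\eta$. Call it $P(m)$. It satisfies
\begin{equation}\label{eq:P}
P(o)=p_o(z)+y_o(z)P(z).
\end{equation}
It is continuous along transversals by (\ref{eq:cont}), and hence continuous on $M$ by (\ref{eq:P}). Define $H_m$ on $[-\delta,\delta]$ by
$$
H_m''(\tau)/H'_m(\tau)=P(n_\tau(m)),\qquad H_m(0)=0,\qquad H'_m(0)=1.
$$
Applying (\ref{eq:P}) in each leaf $L_\tau$ gives
\begin{equation}\label{eq:affine}
H_z\circ h_z=y(z)H_o
\end{equation}
on any interval carried by any segment $[o,z]$. The derivatives $H'_m$ are uniformly bounded above and below. So $h_z'$ is uniformly comparable to $y(z)$ on such intervals. In particular there is a fixed $I=[-a,a]$ which is carried by every segment along which $y\le1$.

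{\em Claim.} For each $\eps>0$ there is $T(\eps)$ such that, if $t\ge T(\eps)$ and $y(x,\cdot)\le1$ on $[0,t]$, then $y(x,t)\le\eps$.

Otherwise there are counterexamples $(x_n,t_n)$ with $x_n\to x$ and $t_n\to\infty$. Let $[o_n,z_n]$ be the corresponding segments. The ray $[o,\eta)$ of $x$ carries $I$. Suppose that $\eta^\tau\in K_{L_\tau}$ for all $\tau\in I$. Then for every $z\in[o,\eta)$, Lemma \ref{lem:shrink} applies to the reversed segment $[z,o]$ and the interval $h_z(I)$, with $R$ given by the Morse lemma. It yields $|I|\le\eps_R(d(o,z))\to0$, which is absurd.

Hence there is a compact interval $J\subset I$, of positive length, such that the vectors at $o^\tau$ pointing to $\eta^\tau$, $\tau\in J$, are all outside $\cM$. By (C2), the vectors at $o_n^\tau$ pointing to $z_n^\tau$ converge to them uniformly. So for large $n$, Lemma \ref{lem:shrink} applies to $[o_n,z_n]$ and $J$, with a fixed $R$. We get $|h_{o_n,z_n}(J)|\to0$, and therefore $y(x_n,t_n)\to0$. This proves the claim.

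Put $T=T(1/2)$. If $y(x,\cdot)\le1$ on $[0,T]$, the claim shows that $y(x,\cdot)$ never reaches $1$ after time $T$, and then that it tends to $0$. Let
$$
\cS=\{x\in\hat M:\ y(x,t)\to0\mbox{ as }t\to+\infty\}.
$$
This set is $B$-invariant, and it contains $\hat M\setminus\cM$ by Proposition \ref{prop:sector}. It is also open. Indeed, for $x\in\cS$ choose $t_1$ with $y(x,\cdot)<1$ on $[t_1,t_1+T]$. For $x'$ near $x$, the maximum of $y(x',\cdot)$ on $[0,t_1+T]$ is attained at some $s<t_1$. Then $y(x'a_s,\cdot)\le1$ on $[0,T]$, so $x'\in\cS$.

If $\cS$ were all of $\hat M$, every long geodesic segment would have contracting holonomy in both directions, which is impossible. So $\hat M\setminus\cS$ is a nonempty closed invariant subset of $\cM$, and equals $\cM$. For each $x\in\cM$, the function $y(x,\cdot)$ must therefore exceed $1$ somewhere on $[0,T]$. This gives the exponential estimate. Finally, a geodesic with both ends in $K_L$ would contain segments with expanding holonomy in both directions. So each $K_L$ is a point.
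\end{proof}

\section{Minimality of the horocycle flow}

\subsection{The two algebraic models}

We continue to assume that $\cM\ne\hat M$. By Proposition \ref{prop:section}, the projection $\cM\to M$ is a homeomorphism. It turns the $B$-action on $\cM$ into an action on $M$ whose orbits are the leaves. Denote by $\psi_t$ the flow on $M$ that corresponds to the geodesic flow, and by $y(m,t)$ the derivative of the holonomy along it. Fix $T$ such that $y(m,T)\ge2$ for all $m$.

\begin{lemma}\label{lem:sol}
If some continuous map $M\to\R/\Z$ is locally strictly increasing along the orbits of $\psi_t$, then $\cF$ is of Sol type.
\end{lemma}

\begin{proof}
A component $\Sigma$ of a fibre is a global cross section of $\psi_t$. Locally it is homeomorphic to the space of orbits of $\psi_t$, for which the horocycle parameter and the transverse parameter are coordinates. So $\Sigma$ is a closed orientable surface, and the leaves of $\cF$ trace a nonsingular foliation on it. Thus $\Sigma$ is a torus, and $M$ is a torus bundle with monodromy in $SL(2,\Z)$.

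There are no compact leaves. By Novikov's theorem, the leaves lift to planes in the universal cover $\tilde M$, and each plane meets a lifted foliation chart in at most one plaque. The planes have exponential growth, hence so does $\pi_1(M)$. The monodromy is therefore hyperbolic, and after passing to a double cover its trace exceeds $2$. Ghys and Sergiescu \cite{GS} proved that on such a bundle every transversely orientable $C^2$ foliation without compact leaves is topologically conjugate to the central stable or central unstable foliation of the linear suspension flow.
\end{proof}

\begin{proposition}\label{prop:algebraic}
In the constant case $\cF$ is of Sol type. In the monotone case it is of Fuchsian type.
\end{proposition}

\begin{proof}
{\em The constant case.} By (\ref{eq:affine}), the charts $H_m$ define a transverse affine structure. Let $\cD:\tilde M\to\R$ be its developing map, and put
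$$
\varphi(m)=-\log\partial_\tau\cD(n_\tau(m))|_{\tau=0}.
$$
Deck transformations change $\varphi$ by constants, and $\varphi(\psi_Tm)-\varphi(m)=\log y(m,T)\ge\log2$. We now argue as in \cite{Schwartzman}. Adding to $\varphi$ a primitive of a small closed $1$-form on $M$, we make these constants rational and keep $\varphi(\psi_Tm)>\varphi(m)$. The function $\int_0^T\varphi(\psi_sm)\,ds$ is then strictly increasing along orbits, and a multiple of it descends to a map $M\to\R/\Z$. Lemma \ref{lem:sol} applies.

\smallskip
{\em The monotone case.} By Proposition \ref{prop:section}, every point of $\partial\tilde L\setminus K_L$ is summable. We first show that the germs $H_{o,\eta}$ at a point $o$ differ from one another by projective maps.

If $f$ ranges over a $C^2$-compact family of increasing diffeomorphisms, then
$$
\log\frac{f(\tau)-f(\tau')}{\tau-\tau'}=\log f'(0)+\frac{f''(0)}{2f'(0)}(\tau+\tau')+o(|\tau|+|\tau'|)
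$$
uniformly. In a cross-ratio the first two terms cancel. So $f$ changes the logarithm of the cross-ratio of four points of $[-r,r]$ by $o(r)$.

Take a sector and four points of its interval $I$. The logarithm of the cross-ratio of their images under $h_z$ changes by $o(y(z))$ when $z$ moves a distance at most $1$. By (\ref{eq:circles}) and Proposition \ref{prop:sector}(iii), its oscillation on $\Omega\cap\partial B(o,t)$ tends to $0$ along some sequence $t\to\infty$. Hence $H_{o,\eta'}\circ H_{o,\eta}^{-1}$ preserves cross-ratios when $\eta,\eta'$ are interior to $A$. Since $\partial\tilde L\setminus K_L$ is connected, all the germs $H_{o,\eta}$ are projectively equivalent.

By Lemma \ref{lem:charts}, the maps $H_{o,\eta}$ thus form a transverse projective structure with $C^2$ charts. Let $\cD:\tilde M\to\R\mathbb P^1$ be its developing map and $\rho:\pi_1(M)\to G$ its holonomy representation. For $m\in\tilde M$, let $\eta(m)$ be the backward endpoint of the $\psi$-orbit of $m$. Define $g(m)\in G$ by the identity of germs
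$$
\cD(n_\tau(m))=g(m)\cdot H_{m,\eta(m)}(\tau).
$$
The map $g$ is $\rho$-equivariant. It is continuous, because it is determined by $2$-jets and because $p_m(\eta(m))$ is, by (\ref{eq:chain}), the uniform limit of $p_m(\psi_{-t}m)$. For $o$ and $z$ in the same plaque, (\ref{eq:base}) gives
\begin{equation}\label{eq:g}
g(o)\cdot H_{o,\eta(o)}=g(z)\,a_{\log y_o(z)}\cdot H_{o,\eta(z)}.
\end{equation}
In particular $g(\psi_tm)=g(m)a_{-\log y(m,t)}$. Put
$$
\Phi(m)=g(m)\,a_{-\beta(m)},\qquad\beta(m)=\frac1T\int_0^T\log y(m,s)\,ds.
$$
Then $\Phi(\psi_tm)=\Phi(m)a_{-b(m,t)}$, where
$$
b(m,t)=\log y(m,t)+\beta(\psi_tm)-\beta(m)=\frac1T\int_0^t\log y(\psi_sm,T)\,ds
$$
is strictly increasing in $t$.

The map $\Phi:\tilde M\to G$ is locally injective. To see this, let $o$ and $z$ be nearby points with $\Phi(o)=\Phi(z)$. Since $\Phi(m)\cdot0=\cD(m)$, they lie in the same plaque. By (\ref{eq:g}), the germs $H_{o,\eta(o)}$ and $H_{o,\eta(z)}$ are proportional, hence equal. So $p_o(\eta(o))=p_o(\eta(z))$, and strict monotonicity gives $\eta(o)=\eta(z)$. Thus $z=\psi_to$ for some $t$, and $b(o,t)=0$ gives $z=o$.

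By invariance of domain, $\Phi$ is a local homeomorphism. Pull back a left-invariant Riemannian metric of $G$. The result is $\pi_1(M)$-invariant, and it is complete because $M$ is compact. So $\Phi$ is a covering, and it lifts to a homeomorphism $\tilde M\to\tilde G$. Under this homeomorphism $\pi_1(M)$ becomes a cocompact lattice acting by left translations. The leaves become the left cosets of the identity component of the stabilizer of $0$, a subgroup isomorphic to $B$.
\end{proof}

\subsection{Hedlund's theorem}

The next proposition is due to Matsumoto \cite[Corollary 1.6]{Mat1}. Since he states it for $C^\infty$ foliations, we reproduce his argument in our setting.

\begin{proposition}[Matsumoto]\label{prop:matsumoto}
If $\cM=\hat M$, then the horocycle flow is minimal.
\end{proposition}

\begin{proof}
A $C^2$ foliation without holonomy has a holonomy invariant measure \cite{Sacksteder}, and in codimension one the leaves in the support of such a measure have polynomial growth \cite{Plante}. So some leaf is not a hyperbolic plane, and the geodesic flow has a closed orbit $\gamma$. Let $o$ be the base point of a vector of $\gamma$. After reversing $\gamma$ if necessary, the holonomy backwards around it maps $[0,a]$ into itself for arbitrarily small $a>0$.

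For such $a$, the backward ray of $\gamma$ carries $[0,a]$. Let $\eta$ be its end, and let $x(\tau)$ be the vector at $o^\tau$ with backward endpoint $\eta^\tau$. By (C2), applied at each point of the ray, the backward orbit of $x(\tau)$ stays as close to $\gamma$ as we wish when $a$ is small. The set
$$
W=\{x(\tau)v_ra_\theta u_s:\ 0<\tau<a,\ |r|<a,\ |\theta|<1,\ |s|<1\}
$$
is open in $\hat M$.

Let $Z$ be a minimal set for the horocycle flow. The accumulation points of $Za_t$ as $t\to+\infty$ form a closed $B$-invariant set. So $Za_t$ meets $W$ for some $t\ge1$, and $Z$ contains a point $x(\tau)v_ra_{\theta-t}$. This point is close to $\gamma$. Letting $a\to0$, we find that $Z$ meets $\gamma$. Hence $\{t:Za_t=Z\}$ is a nontrivial closed subgroup of $\R$. If it were $T\Z$, the sets $Za_t$, $t\in\R/T\Z$, would partition $\hat M$ and define a map excluded by (F3). So $Z$ is $B$-invariant, and $Z=\hat M$.
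\end{proof}

\begin{theorem}\label{thm:hedlund}
Let $\cF$ be a minimal $C^2$ foliation of a closed 3-manifold by hyperbolic surfaces. The following are equivalent:
\begin{itemize}
\item[(i)] the horocycle flow on $\hat M$ is minimal;
\item[(ii)] the action of $B$ on $\hat M$ is minimal;
\item[(iii)] $\cF$ is not algebraic.
\end{itemize}
\end{theorem}

\begin{proof}
Clearly (i) implies (ii). If $\cF$ is algebraic, apply (F2) on a finite cover and project. We obtain a nonempty closed $B$-invariant set with finite fibres. So (ii) implies (iii).

Assume (iii). We may suppose that $\cF$ is transversely oriented. Indeed, its lift to a connected double cover is still minimal, because a minimal set and its image under the deck involution cover the manifold and must therefore meet. The lift is not algebraic either, and minimality of the horocycle flow descends. Now $\cM=\hat M$ by Proposition \ref{prop:algebraic}, and (i) follows from Proposition \ref{prop:matsumoto}.
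\end{proof}

\begin{remark}
{\em There are smooth contact Anosov flows on closed hyperbolic 3-manifolds \cite{FH}. Their central stable foliations are minimal, and are of class $C^{1+\alpha}$ for every $\alpha<1$ \cite{HK}. They are not algebraic. On a finite cover they are orbit foliations of continuous $B$-actions \cite[Section 3]{MMV}, so their horocycle flows are not minimal. Thus Theorem \ref{thm:hedlund} fails in each of these classes. Also, Example 1 of \cite{MMV} shows that Proposition \ref{prop:section} fails in codimension two, even for analytic foliations.}
\end{remark}

\section{Invariant measures for the horocycle flow}

In this section $\cF$ is a $C^\infty$ foliation of a closed manifold by oriented surfaces. We assume that the leafwise metric is {\em H\"older}, meaning that it and its leafwise derivatives are H\"older continuous. This holds for the hyperbolic metric obtained by uniformizing a smooth metric \cite[Theorem 2.1]{DNS}; the estimate for the derivatives follows by interpolation. Hyperbolic charts can then be chosen with smooth transversals and H\"older transition maps $g_{\alpha\beta}$.

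An {\em ergodic measure} will mean an ergodic invariant probability measure $\mu$ for the horocycle flow. Its image under $x\mapsto xa_\theta$ is again ergodic, and we denote it by $\mu a_\theta$. A point $x$ is {\em generic} for $\mu$ if $\frac1{2T}\int_{-T}^T\delta_{xu_s}\,ds\to\mu$. In that case $xa_\theta$ is generic for $\mu a_\theta$.

\begin{lemma}\label{lem:match}
Let $x,x'$ be generic for $\mu,\mu'$, and let $t_n\to\infty$. Let $E,F\subset\R$ be compact, with $E$ of positive measure. Let $\sigma_n,\sigma'_n:E\to[-C,C]$ and $\theta_n:E\to F$ be Borel maps such that $|\sigma_n(s)-\sigma_n(s')|\ge c|s-s'|$, and likewise for $\sigma'_n$. Suppose that
$$
d\bigl(xu_{e^{t_n}\sigma_n(s)}a_{\theta_n(s)},\ x'u_{e^{t_n}\sigma'_n(s)}\bigr)\to0
$$
uniformly on $E$. Then $\mu'=\mu a_\theta$ for some $\theta\in F$.
\end{lemma}

\begin{proof}
Push Lebesgue measure on $E$ forward by the map
$$
s\mapsto\bigl(xu_{e^{t_n}\sigma_n(s)},\ x'u_{e^{t_n}\sigma'_n(s)},\ \theta_n(s)\bigr),
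$$
and take a weak limit along a subsequence. The images of Lebesgue measure under $\sigma_n$ and $\sigma'_n$ have bounded densities. So the first two marginals of the limit are bounded by multiples of $\mu$ and $\mu'$. The limit is nonzero, and is supported on triples $(q,q',\theta)$ with $qa_\theta=q'$. For almost every such triple, $q$ is generic for $\mu$ and $q'$ is generic for $\mu'$.
\end{proof}

\subsection{Transversely conformal foliations}

Let $\cF$ be transversely conformal, of any codimension. This includes all foliations of codimension one, and transversely holomorphic foliations of complex codimension one. Let $Y$ be a minimal set which carries no holonomy invariant measure, and on whose leaves the metric has curvature $-1$. We write $\hat Y$ for its unit tangent bundle, $\cM\subset\hat Y$ for the minimal set of $B$, and $y(x,t)$ for the norm of the derivative of the holonomy.

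Deroin and Kleptsyn \cite[Theorems A and B]{DK} proved that, from {\em every} point of $Y$, the holonomy along almost every Brownian path contracts a transverse neighbourhood at a fixed exponential rate. By bounded distortion, its derivative also decays exponentially. A Brownian path in $\H$ escapes at linear speed and follows, with sublinear error, a geodesic ray of uniformly distributed direction. Since $\log y$ is Lipschitz along the leaves, there is $\alpha>0$ such that
\begin{equation}\label{eq:DK}
\sup_{t\ge0}e^{\alpha t}y(xu_s,-t)<\infty\quad\mbox{for every }x\in\hat Y\mbox{ and almost every }s.
\end{equation}

\begin{lemma}\label{lem:local}
Given $\eps>0$, every $x_0\in\hat Y$ has a neighbourhood $W$ with the following property. If $x,x'$ are generic for $\mu,\mu'$, and there are arbitrarily large $t$ for which $xa_t$ and $x'a_t$ both lie in $W$, then $\mu'=\mu a_\theta$ with $|\theta|\le\eps$.
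\end{lemma}

\begin{proof}
By (\ref{eq:DK}), there is a compact set $E\subset[0,1]$ of positive measure such that $y(x_0u_s,-t)\le Ce^{-\alpha t}$ for $s\in E$ and $t\ge0$. By the usual contraction lemma \cite[Section 2.1]{DK}, the holonomy along these backward rays is defined on transverse balls of a fixed radius, where it has Lipschitz constant at most $Ce^{-\alpha t/2}$.

Let $w\in W$ and $s\in E$. Follow the leaf of $wu_s$ through a chain of charts covering the backward orbit of $x_0u_s$. Let $w_k$ be the point of this leaf that has the same $G$-coordinate as $x_0u_sa_{-k}$. Since the transition maps are H\"older,
$$
w_0=wu_sg_0,\qquad w_k=w_{k-1}a_{-1}g_k,\qquad d(g_k,e)\le\kappa e^{-\beta k}.
$$
Here $\beta>0$ is fixed, and $\kappa\to0$ as $W$ shrinks.

Such a pseudo-orbit of the geodesic flow of $\H$ is shadowed by a true orbit, with an error tending to $0$. The $u$-components of the errors are corrected at time $0$, where they have been multiplied by $e^{-k}$; the diagonal components form a convergent series; and the $v$-components decay. Thus there are Borel functions $\sigma_w(s)=s+O(\kappa)$ and $\theta_w(s)=O(\kappa)$ on $E$ such that
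\begin{equation}\label{eq:shadow}
d\bigl(x_0u_sa_{-t},\ wu_{\sigma_w(s)}a_{\theta_w(s)-t}\bigr)\le\omega(t)\qquad(t\ge0).
\end{equation}
The function $\omega$ is independent of $w$ and $s$, tends to $0$ at infinity, and is uniformly small when $W$ is small.

For small $W$ we have $|\sigma_w(s')-\sigma_w(s)|\ge\frac12|s'-s|$. To see this, define $t\ge0$ by $e^{-t}=|s'-s|$, and put $q=x_0u_sa_{-t}$ and $r=e^t(\sigma_w(s')-\sigma_w(s))$. If $|r|\le\frac12$, then (\ref{eq:shadow}), applied to $s$ and to $s'$, shows that $qu_r$ is very close to $qu_{\pm1}$. This is impossible, since $\hat Y$ is compact and has no periodic horocycles.

Finally take $w=xa_t$ and $w'=x'a_t$ in $W$. By (\ref{eq:shadow}), the points $xu_{e^t\sigma_w(s)}a_{\theta_w(s)}$ and $x'u_{e^t\sigma_{w'}(s)}a_{\theta_{w'}(s)}$ are within $2\omega(t)$ of each other. Lemma \ref{lem:match} applies, with the functions $\theta_w-\theta_{w'}$.
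\end{proof}

\begin{theorem}\label{thm:conformal}
Let $Y$ be as above. Every horocycle-invariant probability measure on $\hat Y$ is supported on $\cM$, and one of the following holds:
\begin{itemize}
\item[(i)] the horocycle flow on $\hat Y$ is uniquely ergodic;
\item[(ii)] the ergodic measures form a single periodic orbit $\{\mu a_t:t\in\R/T\Z\}$, and there is a continuous map $\Theta:\cM\to\R/T\Z$ with $\Theta(xu_sa_t)=\Theta(x)+t$.
\end{itemize}
In particular, if the $B$-action on $\hat Y$ is minimal, then the horocycle flow is minimal and uniquely ergodic.
\end{theorem}

\begin{proof}
Cover $\hat Y$ by $N$ of the neighbourhoods given by Lemma \ref{lem:local} for $\eps=1$. Let $x$ be generic for an ergodic measure $\mu$. For each $t$, two of the points $xa_{2j}a_t$, $0\le j\le N$, lie in the same neighbourhood. The same pair $j\ne j'$ and the same neighbourhood occur for arbitrarily large $t$. Hence $\mu a_{2j'}=\mu a_{2j+\theta}$ with $|\theta|\le1$. So $\mu$ is fixed or periodic under the geodesic flow. The average $\nu$ of its orbit is $B$-invariant, and its support contains $\cM$ by (F1).

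Let $\mu'$ be another ergodic measure, with average $\nu'$. Let $W$ be a neighbourhood, as in Lemma \ref{lem:local}, of a point of $\cM$. Then $(\nu\times\nu')(W\times W)>0$. By Poincar\'e recurrence for the diagonal geodesic flow, the lemma applies to some points generic for translates of $\mu$ and $\mu'$. So $\mu'$ is a translate of $\mu$. By ergodic decomposition, $\nu$ is now the only $B$-invariant probability measure. Since $B$ is amenable, $\cM$ carries such a measure. Hence the support of $\nu$ is $\cM$, and all the ergodic measures are supported on $\cM$.

If $\mu$ is fixed we have (i). Otherwise let $T$ be its least period. For $\nu$-almost every $x$, define $\Theta(x)\in\R/T\Z$ by requiring that $x$ be generic for $\mu a_{\Theta(x)}$. Given $\eps$, let $W$ be as in Lemma \ref{lem:local}. By Poincar\'e recurrence, $\Theta(x)$ and $\Theta(x')$ are within $\eps$ for $\nu\times\nu$-almost every $(x,x')\in W\times W$. So the essential oscillation of $\Theta$ vanishes at every point of $\cM$, and $\Theta$ agrees almost everywhere with a continuous function on $\cM$. The identity in (ii) holds almost everywhere, and hence everywhere.

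If $\cM=\hat Y$, then (ii) is excluded by (F3). The unique invariant measure has full support, so the flow is minimal.
\end{proof}

\subsection{Furstenberg's theorem}

\begin{theorem}\label{thm:furstenberg}
Let $\cF$ be a minimal $C^\infty$ foliation of a closed 3-manifold by hyperbolic surfaces, with H\"older leafwise metric. Then either the horocycle flow is uniquely ergodic, or $\cF$ is of Sol type and the ergodic measures form a single periodic orbit of the geodesic flow. In particular, if $\cF$ is not algebraic, the horocycle flow is both minimal and uniquely ergodic.
\end{theorem}

The second alternative occurs in Example 2 of \cite{MMV}, where the ergodic measures are carried by a circle of tori.

\begin{proof}
Suppose first that there is no holonomy invariant measure, and apply Theorem \ref{thm:conformal} with $Y=M$. In case (ii) we have $\cM\ne\hat M$, by (F3). On a transversely oriented cover the minimal set of $B$ is then also proper, and $\Theta$ lifts to it. Lemma \ref{lem:sol} shows that $\cF$ is of Sol type.

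Now suppose that there is a holonomy invariant measure. This case is closely related to the theorem of \cite{ADMV2} on Riemannian foliations, but we give a direct proof of unique ergodicity. We may assume that $\cF$ is transversely oriented. The transverse measure has full support and no atoms. In the coordinates that it defines, holonomy acts minimally by translations. So the measure is unique up to scale, and the leaves have no holonomy. They have polynomial growth \cite{Plante}.

A $B$-invariant probability measure projects to a harmonic measure on $M$ \cite{BM}. It is determined by this projection, by uniqueness of the Poisson representation of the leafwise densities. When the leaves have subexponential growth, every harmonic measure is completely invariant \cite{Kaimanovich}. So the only $B$-invariant probability measure is the $G$-invariant measure $\nu$ given by the transverse measure. It is ergodic for $G$, and therefore for the horocycle flow, by Moore's theorem. It now suffices to show that each ergodic measure $\mu$ satisfies $\mu a_\theta=\mu$ for some $\theta\ne0$. For then the average of its orbit is $\nu$, and the ergodicity of $\nu$ forces $\mu=\nu$.

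The leaves are not hyperbolic planes, so one of them contains a closed geodesic. This loop has no holonomy, and persists in all nearby leaves. By minimality and compactness, there is a compact set $Q\subset G$ of hyperbolic elements which meets the stabilizer of every point of $\hat M$. Let $x$ be generic for $\mu$. Choose $t_n\to\infty$ and $\gamma_n\in Q$ with $xa_{t_n}\gamma_n=xa_{t_n}$ and $\gamma_n\to\gamma$.

Let $\sigma_n$ and $\sigma$ be the M\"obius maps given by $\gamma_n$ and $\gamma$. Since $\gamma$ is hyperbolic, there is a compact interval $E$ on which $\sigma$ has no pole and $\sigma'\ne1$. For large $n$ and $s\in E$, matrix multiplication gives
$$
\gamma_nu_s=u_{\sigma_n(s)}\,a_{\theta_n(s)}\,v_{r_n(s)},\qquad\theta_n(s)=\log\frac{d\sigma_n}{ds}(s).
$$
Here $r_n$ is bounded, and $\theta_n$ takes values in a fixed compact subset of $\R\setminus\{0\}$. Multiply on the left by $xa_{t_n}$ and on the right by $a_{-t_n}$. We obtain
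$$
xu_{e^{t_n}s}=xu_{e^{t_n}\sigma_n(s)}\,a_{\theta_n(s)}\,v_{e^{-t_n}r_n(s)}.
$$
By Lemma \ref{lem:match}, $\mu a_\theta=\mu$ for some $\theta\ne0$.

The last assertion follows from Theorem \ref{thm:hedlund}.
\end{proof}

\begin{corollary}
Let $\cF$ be as in Theorem \ref{thm:furstenberg}, and not of Sol type. Let $f$ be a continuous function on $M$. The averages of $f$ over circles, or discs, of radius $r$ in the universal covers of the leaves converge as $r\to\infty$, uniformly in the centre, to the integral of $f$ against the unique harmonic measure.
\end{corollary}

\begin{proof}
Large circles approximate horocycles. So every weak limit of the uniform measures on their inward normal vectors is invariant under the horocycle flow, and is therefore its unique invariant measure. This measure is $B$-invariant, and by \cite{BM} its projection is the unique harmonic measure. The statement for discs follows by integration.
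\end{proof}

Our arguments use a one-dimensional or conformal transversal. They do not settle the question of \cite{MMV} for other smooth foliations of higher codimension. Nor does Theorem \ref{thm:hedlund} cover exceptional minimal sets, since Lemma \ref{lem:shrink} uses the density of the leaves in whole transverse intervals.

\medskip
{\em {\bf Question:} Let $Y$ be an exceptional minimal set, with hyperbolic leaves, of a smooth foliation of a closed 3-manifold. Is the horocycle flow on $\hat Y$ always minimal?}

\end{document}
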